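\documentclass[12pt,reqno]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{Fre\u{\i}man}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ex}{ex}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Counting sets with given doubling in the whole range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $n$ and $m$, we find the number of $k$-sets $A\subset\{1,\dots,n\}$
with $|A+A|\le m$ to within a factor of $2^{o(k)}$. The answer is explicit
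unless $m$ and $n$ are both of order $k^2$, in which case it is the solution
of an entropy maximisation problem. As a consequence, we find the exact range
in which a conjecture of Alon, Balogh, Morris and Samotij holds.
\end{abstract}

\maketitle

\section{Introduction}

The problem of counting the sets in
\[
\Lambda=\Lambda_{n,k,m}=\big\{A\subset[n] : |A|=k \text{ and } |A+A|\le m\big\}
\]
goes back to Green~\cite{Gre}, who used it to bound the clique number of
random Cayley graphs. Only the range $2k-1\le m\le\min\{2n,\binom{k+1}2\}$ is
of interest, and we assume it throughout. Asymptotic notation refers to
$k\to\infty$, and logarithms are natural.

For $m=O(k)$, Green and Morris~\cite{GM} determined $|\Lambda|$ up to a factor
of $2^{o(k)}n^{o(1)}$ except when $k=\Theta(\log n)$, and asked what happens in
that regime. Alon, Balogh, Morris and Samotij~\cite{ABMS} had conjectured that
\begin{equation}\label{eq:abms}
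|\Lambda|\le 2^{o(k)}\binom{m/2}{k}
\end{equation}
whenever $\log n=o(k)$ and $m=o(k^2)$. Campos~\cite{Cam} proved this for
$m=o(k^2/(\log n)^3)$, and recorded a counterexample of Morris with
$m\gg k^2/\log n$. Liu, Mattos and Szab\'o~\cite{LMS} reached
$m=o(k^2/(\log n)^2)$. Most recently, Campos, Dahia and Marciano~\cite{CDM}
answered the question of Green and Morris by determining $|\Lambda|$ up to a
factor of $2^{o(k)}$ for all $m\le\min\{k^{1+\alpha},n/4\}$, where $\alpha>0$
is a small constant. Here we obtain the same precision with no restriction on
the parameters.

The answer comes from two constructions. For $d\in[k-1]$, put
\[
t(d)=m-(d+1)k+\binom{d+1}2
\qquad\text{and}\qquad
\lambda(d)=k-d+1+\lfloor t(d)/2\rfloor ,
\]
and call $d$ \emph{admissible} if $t(d)\ge0$. In the first construction, which
is the one in \cite{GM,Cam,CDM}, we take $k-d+1$ elements of an arithmetic
progression of length $\lambda(d)$ and add any $d-1$ further points. In the
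second, we take $d$ progressions with a common difference whose lengths add up
to $k$. Both give members of $\Lambda$, and they suggest the quantity
\[
\Phi=\max_{d\text{ admissible}}\; n^2\binom{n}{d-1}
\max\bigg\{\binom{\lambda(d)}{k-d+1},\binom kd\bigg\}.
\]

\begin{thm}\label{thm:main}
If $\min\{m/k^2,\,k^2/n\}\to0$, then $|\Lambda_{n,k,m}|=2^{o(k)}\,\Phi$.
\end{thm}

When $m=o(k^2/\log k)$ we have $d!=2^{o(k)}$ for every admissible $d$, and we
recover the formula
$2^{o(k)}\sum_d n^{d+1}\binom{\lambda(d)}{k-d+1}$ of \cite{CDM}. Beyond that
point the factor $n^{d+1}$ can be too large, and once $d$ is linear in $k$ the
second construction can beat the first. In the regime $k=\Theta(\log n)$ of
Green and Morris, Theorem~\ref{thm:main} covers every value of $m$.

The hypothesis of Theorem~\ref{thm:main} cannot be dropped. If
$m=2n\sim\alpha k^2$ with $0<\alpha<1/2$, then $|\Lambda|=\binom nk$. However,
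the term $d=\lfloor\eps k\rfloor$ of $\Phi$ exceeds this by a factor of at
least $(\eps^{-\eps}(1-\eps/\alpha)-o(1))^k$, which is exponentially large for
small $\eps$. In this critical window we obtain a variational formula instead.
For a probability density $f$ on $\R$, write
\[
h(f)=-\int f\log f\qquad\text{and}\qquad S(f)=\int\big(1-e^{-(f*f)/2}\big).
\]

\begin{thm}\label{thm:window}
Fix $\alpha,\beta>0$, and let $H(\alpha,\beta)$ be the supremum of $h(f)$ over
the probability densities $f$ on $[0,\beta]$ with $S(f)\le\alpha$. If
$m\sim\alpha k^2$ and $n\sim\beta k^2$, then
\[
|\Lambda_{n,k,m}|=\big(e^{1+H(\alpha,\beta)+o(1)}\,k\big)^k .
\]
\end{thm}

Every sequence of parameters has a subsequence to which one of these two
theorems applies. Theorem~\ref{thm:main} also closes the logarithmic gap left
in \cite{LMS}, and identifies the constant in the threshold.

\begin{cor}\label{cor:abms}
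Let $\log n=o(k)$ and $2k\le m=o(k^2)$. Then \eqref{eq:abms} holds if and only
if $m\log(n/m)\le(1+o(1))k^2$.
\end{cor}

Our main tool is a stability theorem for \Fr's lemma. The \emph{rank} of a
finite set $A$ in a real vector space is the dimension of its affine hull. If
$A$ has rank $d$, we define its \emph{excess} to be
\[
\ex(A)=|A+A|-(d+1)|A|+\binom{d+1}2,
\]
so \Fr's lemma~\cite[Lemma~1.14]{Fre} says that $\ex(A)\ge0$. An element
$x\in A$ is an \emph{apex} if there is no solution of $x+y=x'+y'$ in $A$ with
$\{x,y\}\ne\{x',y'\}$.

\begin{thm}\label{thm:stab}
There is an absolute constant $C$ with the following property. Every $k$-set
$A\subset\R^d$ of rank $d\ge1$ with no apex can be partitioned into at most
\[
d+C\bigg(\frac{\ex(A)}{d}+\frac{k\log k}{d^{1/25}}\bigg)
\]
arithmetic progressions with a common difference.
\end{thm}

Stability results for \Fr's lemma in fixed dimension are due to
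Stanchescu~\cite{Sta}, and other robust forms of the lemma appear in
\cite{JM,CDM1,CDM,MSZ}. What we need from Theorem~\ref{thm:stab} is that $d$
may be linear in $k$, and that the leading term is exactly $d$.

\section{Overview of the proof}

We outline the upper bound in Theorem~\ref{thm:main}. From now on we write
$\ell=\log k$. Following Green~\cite{Gre}, we replace $A$ by a \Fr{} isomorphic
set of the largest possible rank $d$, and pay $n^{d+1}$ to map it back into
$[n]$. The difficulty is that the rest of the count must be governed by the
excess $t$ of this set, which may be much smaller than $m$.

Suppose first that $t\le k^2/\ell^{250}$. Deleting the apexes does not change
$t$. If what remains has a sumset larger than $k+t$ by a power of $\ell$, then
Theorem~\ref{thm:stab} says that $A$ essentially comes from the second
construction. Otherwise we place most of $A$ in a container of size about
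$k+t/2$. Our containers are the sets of points $x$ with $x+P\subset T+T$, where
$T$ is a random sample of $A$ and $P$ is a small subset of $A$, usually one of
its convex layers. Their size is bounded by an inequality of Matolcsi and
Ruzsa, which takes the place of the supersaturation theorem of \cite{CDM}.

Sets of larger excess matter only when $\log n\le\ell^{252}$. Here the problem
is the exceptional elements: there may be many more than $k/\ell$ of them, so
we cannot pay a power of $k$ for each. We therefore forget the additive
relations that have little effect on the sumset. The relations that survive
can be generated in many ways, and double counting shows that an exceptional
element then costs little more than a typical one.

\subsection{Organisation of the paper}
Section~\ref{sec:main} reduces the upper bound in Theorem~\ref{thm:main} to
Theorem~\ref{thm:stab} and two propositions. These three results are proved in
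Sections~\ref{sec:cont}--\ref{sec:large}. Section~\ref{sec:lower} contains the
lower bound, and Section~\ref{sec:window} the proof of
Theorem~\ref{thm:window}. Some binomial estimates, including the deduction of
Corollary~\ref{cor:abms}, are left to Appendix~\ref{sec:calc}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We begin with a consequence of the usual proof of \Fr's lemma.

\begin{lem}\label{lem:mono}
If $\emptyset\ne B\subset A\subset\R^d$ are finite, then
$|B+B|\le\ex(A)+(\rank B+1)|A|$.
\end{lem}

\begin{proof}
Deleting a vertex $v$ of $\conv A$ does not increase the excess. Indeed, if the
rank drops, then exactly $|A|$ sums are lost and the excess is unchanged.
Otherwise, take a facet of $\conv(A\setminus\{v\})$ visible from $v$. We lose
$2v$, and also $v+u$ for each of the at least $\rank A$ points $u\in A$ on this
facet.

Let $F$ be the affine hull of $B$. A set not contained in $F$ has a vertex
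outside $F$, so repeated deletion gives $\ex(A\cap F)\le\ex(A)$. This implies
the lemma.
\end{proof}

Next we recall the linear algebra of \cite{Gre}. A \emph{quadruple} is a vector
$\be_i+\be_j-\be_{i'}-\be_{j'}\in\R^k$, so there are at most $k^4$ quadruples,
including $0$. Given an enumeration $a=(a_1,\dots,a_k)$ of $A\subset\Z$, let
$\cR(a)$ be the span of the quadruples orthogonal to $a$. This space determines
the \Fr{} isomorphism class of $A$. For a subspace $\cR\subset\cR(a)$, let
$A_\cR$ be the image of $\{\be_1,\dots,\be_k\}$ in $\R^k/\cR$. It is a $k$-set
of rank $k-1-\dim\cR$ that maps linearly onto $A$.

The set $A^*=A_{\cR(a)}$ is \Fr{} isomorphic to $A$, and its rank $d$ is the
\emph{\Fr{} dimension} of $A$. By \Fr's lemma, $d+1\le2|A+A|/k$. There are at
most $k^{4k}$ isomorphism classes of $k$-sets, and a class of dimension $d$
contains at most $n^{d+1}$ subsets of $[n]$.

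The next two propositions are proved in Sections~\ref{sec:cont}
and~\ref{sec:large}.

\begin{prop}\label{prop:classes}
For each $t\ge0$, the $k$-sets $A\subset\Z$ with $\ex(A^*)=t$ and
\[
|A+A|\le m_0:=\min\big\{(k+t)\ell^{101},\,k^2/\ell^{120}\big\}
\]
lie in at most $2^{o(k)}\binom{k+\lfloor t/2\rfloor}{k}$ \Fr{} isomorphism
classes.
\end{prop}

\begin{prop}\label{prop:large}
The upper bound in Theorem~\ref{thm:main} holds if $m\ge k^2/\ell^{250}$ and
$\log n\le\ell^{252}$.
\end{prop}

Combining the first with Theorem~\ref{thm:stab}, we can count the sets of
small excess in each dimension separately.

\begin{lem}\label{lem:small}
Let $d\in[k-1]$ and $t\le k^2/\ell^{250}$. The number of $k$-sets
$A\subset[n]$ of \Fr{} dimension $d$ with $\ex(A^*)=t$ is at most
\[
2^{o(k)}\,\frac{n^{d+1}}{d!}
\max\bigg\{\binom{k-d+1+\lfloor t/2\rfloor}{k-d+1},\binom kd\bigg\}.
\]
\end{lem}

\begin{proof}
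Suppose that $A$ has $j$ apexes, and let $A_0$ consist of the other $k_0=k-j$
elements. Deleting an apex lowers the dimension by one and preserves the
excess. So $A_0$, if it is not empty, has no apex and has dimension $d_0=d-j$
and excess $t$. There are at most $n^j/j!$ choices for the apexes. If
$k_0\le k/\ell^2$, then there are at most $k^{4k_0}n^{d-j+1}$ choices for
$A_0$, which suffices because $d!/j!\le k^{k_0}$. We may therefore assume that
$k_0>k/\ell^2$.

Suppose that $|A_0+A_0|\ge(k_0+t)\ell^{100}$. Then
$d_0\ge(1+t/k_0)(\ell^{100}-1)$. Applying Theorem~\ref{thm:stab} to $A_0^*$ and
treating the apexes as singletons, we partition $A$ into
$q\le d+O(k/\ell^3)$ progressions with a common difference. Listing the
progressions in any order gives $q!$ enumerations $a$ of $A$. The sequence of
their lengths has at most $\binom kq$ values, and it determines a subspace of
$\cR(a)$ of dimension at least $k-q-1$. Hence $q\ge d$, and $q-d$ further
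quadruples determine $\cR(a)$. The number of such sets is thus at most
\[
\binom kq k^{4(q-d)}\frac{n^{d+1}}{q!}\le k^{5(q-d)}\binom kd\frac{n^{d+1}}{d!},
\]
and $k^{5(q-d)}=2^{o(k)}$.

In the remaining case we have
$|A_0+A_0|<(k_0+t)\ell^{100}\le2k_0^2/\ell^{146}$, so $d_0\le k/\ell^{100}$.
By Proposition~\ref{prop:classes}, applied with $k_0$ in place of $k$, there
are at most $2^{o(k)}n^{d_0+1}\binom{k_0+\lfloor t/2\rfloor}{k_0}$ choices for
$A_0$. Since $k_0=k-d+d_0$, replacing $k_0$ by $k-d+1$ and $j!$ by $d!$ costs a
factor of $k^{O(d_0)}=2^{o(k)}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
By Proposition~\ref{prop:large}, we may assume that $m<k^2/\ell^{250}$ or
$\log n>\ell^{252}$. If $A\in\Lambda$ has dimension $d$ and $t=\ex(A^*)$, then
$0\le t\le t(d)$, so $d$ is admissible. Either $d=o(k)$ or $d=o(n)$, and in
both cases $n^{d+1}/d!\le2^{o(k)}n^2\binom n{d-1}$. Hence, by
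Lemma~\ref{lem:small}, at most $2^{o(k)}\Phi$ sets have $t\le k^2/\ell^{250}$.

If $t>k^2/\ell^{250}$, then $\log n>\ell^{252}$. Moreover,
$d'=d+\lfloor k/\ell^{250}\rfloor$ is admissible, because
$t\le t(d)\le\binom{k-d}2$ and $t(d')\ge t(d)-(d'-d)k$. The number of sets of
dimension $d$ is then at most $k^{4k}n^{d+1}\le n^{d'+1}/k^k\le\Phi$.
\end{proof}

\section{Containers for sumsets}\label{sec:cont}

In this section we prove Proposition~\ref{prop:classes}. Given $T\subset B$,
call $(x,y)\in B^2$ \emph{bad} if $x+y\notin T+T$. As in \cite{CDM1,AP}, a
random sample leaves few bad pairs.

\begin{lem}\label{lem:sample}
Let $B$ be a subset of a real vector space with $|B|\le k$ and
$|B+B|\le m$, and let $0<p\le1$. Then some $T\subset B$ with $|T|\le3pk$ has at
most $3m/p^2$ bad pairs.
\end{lem}

\begin{proof}
Keep each element independently with probability $p$. A sum with $r$ ordered
representations contributes at most $re^{-p^2r/2}\le p^{-2}$ to the expected
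number of bad pairs. Now apply Markov's inequality twice.
\end{proof}

We use three known results.

\begin{thm}[Matolcsi and Ruzsa {\cite[Theorem~1.4]{MR}}]\label{thm:mr}
If $P$ and $X\subset\conv P$ are finite and $\rank P=r$, then
$|X+P|\ge(r+1)|X|-\binom{r+1}2$.
\end{thm}

\begin{thm}[Pl\"unnecke's inequality, see {\cite[Chapter~6]{TV}}]\label{thm:pl}
If $X\ne\emptyset$ and $|X+P|\le K|X|$, then the $j$-fold sumset of $P$
satisfies $|jP|\le K^j|X|$ for every $j\ge1$.
\end{thm}

\begin{thm}[Ruzsa \cite{Ruz}, Kelley and Meka \cite{KM}]\label{thm:km}
There is $c>0$ such that every finite non-empty set $P$ in a real vector space
with no non-trivial three-term progression satisfies
$|P+P|\ge c\exp\big((\log|P|)^c\big)|P|$.
\end{thm}

The last of these combines Ruzsa's inequality
$|P+P|\ge\frac12(|P|/r_3(|P|))^{1/4}|P|$ with the Kelley--Meka bound
$r_3(N)\le N\exp(-\Omega((\log N)^{1/12}))$.

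For finite sets $T$ and $P$, define
\[
X(T,P)=\{x\in\conv P : x+P\subset T+T\}.
\]
If $\rank P=r$, then Theorem~\ref{thm:mr} gives
\begin{equation}\label{eq:mr}
|X(T,P)|\le\frac{|T+T|}{r+1}+\frac r2 .
\end{equation}
On the line, this already yields good containers.

\begin{lem}\label{lem:line}
Let $B\subset\R$ satisfy $|B|\le k$ and $|B+B|\le m$, where $1\le m\le k^2$,
and put $p=(m/k^2)^{1/4}$. There are $T,P\subset B$ with $|T|\le3pk$ and
$|P|\le2$ such that $X=X(T,P)$ satisfies $|X|\le(|B+B|+1)/2$ and
$|B\setminus X|\le7pk$.
\end{lem}

\begin{proof}
If $|B|\le7pk$, take $T=P=\emptyset$. Otherwise take $T$ from
Lemma~\ref{lem:sample}, so that there are at most $3p^2k^2$ bad pairs. For
$i\le\lceil pk\rceil$, let $P_i$ consist of the $i$th smallest and the $i$th
largest element of $B$. For some $P=P_i$, at most $3pk$ bad pairs $(x,y)$ have
$y\in P$. At most $4pk$ elements of $B$ lie outside $\conv P$, and the bound on
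$|X|$ is \eqref{eq:mr}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:classes}]
We first move most of $A$ into a small host set. Apply Lemma~\ref{lem:sample}
to $A^*$ with $p=\ell^{-3}$ to obtain $T_0$. By averaging, there is
$y\in A^*$ such that $x+y\in T_0+T_0$ for all but $3m_0\ell^6/k\le k/\ell^2$
elements $x\in A^*$. Let $V$ be the quotient of $\R^{T_0}$ by all the relations
$x_1+\dots+x_4=y_1+\dots+y_4$ that hold in $T_0$, and let $\Sigma\subset V$ be
the set of sums of two generators. Then $|\Sigma|\le k^2$. There are only
$k^{O(|T_0|)}=2^{o(k)}$ possibilities for $(V,\Sigma)$, since at most $|T_0|$
relations span the rest.

The natural linear map on $V$ restricts to a \Fr{} isomorphism from $\Sigma$
to $T_0+T_0$. Let $B\subset\Sigma$ be the preimage of $A^*+y$. Then
$|B|\ge k-k/\ell^2$, and $B$ is \Fr{} isomorphic to a subset of $A$. Linear
maps do not increase rank, so Lemma~\ref{lem:mono} gives
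\begin{equation}\label{eq:her}
|B'+B'|\le t+(\rank B'+1)k\qquad\text{for all non-empty }B'\subset B.
\end{equation}

We claim that there is $X\subset\Sigma$, determined in one of three ways by two
sets $T,P\subset\Sigma$ of size $O(k/\ell^3)$, such that
\begin{equation}\label{eq:container}
|X|\le(1+o(1))(k+t/2)\qquad\text{and}\qquad|B\setminus X|=O(k/\ell^2).
\end{equation}
Put $s=\lceil\ell^{103}\rceil$.

\smallskip
\emph{Case 1: deleting at most $k/\ell^2$ elements of $B$ always leaves a set
of rank at least $s$.} Take $T\subset B$ from Lemma~\ref{lem:sample} with
$p=\ell^{-3}$. At most $k/\ell^2$ elements $y$ are in more than $3m_0\ell^8/k$
bad pairs $(x,y)$. Choose a set $P$ of $s$ affinely independent points among
the others, and let $X=\{x\in\Sigma: x+P\subset T+T\}$. Then
$|B\setminus X|\le3sm_0\ell^8/k\le k/\ell^2$. With $j=\lceil2\ell\rceil$, we
have $|X|\le e^j$, and Theorem~\ref{thm:pl} gives
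\[
(s/j)^j\le\binom{s+j-1}{j}=|jP|\le(m_0/|X|)^j|X| .
\]
Hence $|X|\le ejm_0/s\le k+t/2$.

\smallskip
In the other two cases there is $B_0\subset B$ of rank less than $s$ with
$|B\setminus B_0|\le k/\ell^2$. By \eqref{eq:her}, $|B_0+B_0|\le t+sk$.

\smallskip
\emph{Case 2: $t\ge k\ell^{104}$.} Fix for each host a linear map
$\pi\colon V\to\R$ that is injective on $\Sigma+\Sigma$. Apply
Lemma~\ref{lem:line} to $\pi(B_0)$ with $m=m_0$, so that $p\le\ell^{-30}$, and
pull the container back to $\Sigma$. Its size is at most
$(t+sk+1)/2=(1+o(1))t/2$.

\smallskip
\emph{Case 3: $t<k\ell^{104}$.} Now $|B_0+B_0|\le3k\ell^{104}$. Let $P_i$ be
the vertex set of $\conv B_i$, and let $B_{i+1}=B_i\setminus P_i$. No $P_i$
contains a three-term progression, so $|P_i|\le k/\ell^{300}$ by
Theorem~\ref{thm:km}. Put $b=\lceil\ell^{113}\rceil$. The sets $B_i$ with
$i<bs$ omit at most $k/\ell^2$ elements of $B_0$, and some $b$ consecutive ones
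have the same rank $r$, where $1\le r<s$.

Apply Lemma~\ref{lem:sample} with $p=\ell^{-3}$ to the first of these $b$
sets, obtaining $T$ with at most $9k\ell^{110}$ bad pairs. For one of the $b$
disjoint layers $P=P_i$, at most $9k/\ell^3$ bad pairs $(x,y)$ have $y\in P$.
Thus $X=\Sigma\cap X(T,P)$ contains all but $9k/\ell^3$ elements of $B_i$.
Finally, $|T+T|\le t+(r+1)k$ by \eqref{eq:her}, so \eqref{eq:mr} gives
$|X|\le k+t/2+s$. This proves the claim.

\smallskip
There are $2^{o(k)}$ choices for the host and for $X$. By \eqref{eq:container}
and Lemma~\ref{lem:binom}, there are then at most
$2^{o(k)}\binom{k+\lfloor t/2\rfloor}k$ choices for $B\cap X$. This set is
\Fr{} isomorphic to a subset of $A$ with $k-O(k/\ell^2)$ elements, whose
dimension is at most $4m_0/k\le k/\ell^2$. So $\cR(a)$ is spanned by the
relations of that subset and $O(k/\ell^2)$ further quadruples, for which there
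are $2^{o(k)}$ choices.
\end{proof}

\section{Stability for \Fr's lemma}\label{sec:stab}

As in \cite{CDM1,CDM,MSZ}, we cut the set into fibres over a subspace of low
dimension. We choose the subspace so that enlarging it merges few fibres. The
next lemma shows that this forces most pairs of fibres to have distinct sums.

\begin{lem}\label{lem:sidon}
Let $Z$ be a set of $N$ points in a real vector space, and let $q\le M$ be a
positive integer. Suppose that $|Z/V|\ge N-M\dim V$ for every subspace $V$.
Then there are at most $80(NM)^{3/2}/q$ pairs $(z,y)\in Z^2$ such that
$z+y-y'\in Z$ for at least $q$ points $y'\in Z\setminus\{z,y\}$.
\end{lem}

\begin{proof}
We may assume that $q\le M\le N$. Taking $V$ to be a line shows that each
non-zero difference has at most $M$ representations in $Z$. For each pair
$(z,y)$ as in the statement, select exactly $q$ points $y'$, and put the edges
$\{y,y'\}$ in a graph $G_z$. This graph has $e_z\le NM$ edges. Its maximum
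degree is at most $2M$, because a vertex has at most $q$ edges in the role of
$y$, and at most $M$ in the role of $y'$, as $z-y'\ne0$.

Let $T\subset Z$ keep each point independently with probability
$p=1/(10\sqrt{NM})$. By inclusion--exclusion, $T$ contains an edge of $G_z$
with probability at least
\[
e_zp^2-2Me_zp^3-e_z^2p^4/2\ge e_zp^2/2 .
\]
If it does, then $z$ is congruent to another point of $Z$ modulo the span of
$T-T$. By hypothesis, this is true of at most $2M|T|$ points $z$. Taking
expectations, we get $\sum_ze_z\le4MN/p=40(NM)^{3/2}$. The number of pairs is
at most $2\sum_ze_z/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Put $t=\ex(A)$, $\gamma=d^{-1/25}$ and $\Delta=\gamma k\log k$. Implicit
constants below do not depend on $C$. The partition into singletons works
unless $t\le dk/C$ and $\Delta\le k/C$, so we assume both. In particular, $d$
is large and $|A+A|\le2dk$.

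\smallskip
\emph{Step 1: the fibres.} Let $\rho=1/(\gamma d)$, and choose a subspace $W$
that maximises
\[
\sum_{x\in A}\log_2|A\cap(x+W)|-\rho k\dim W .
\]
Comparison with $W=0$ gives $w:=\dim W=O(d\Delta/k)$. The \emph{fibres} are the
non-empty sets $A_z=A\cap z$ with $z\in\R^d/W$.

Let $V$ be a subspace of $\R^d/W$, and set aside one largest fibre in each
coset of $V$. The other fibres have total size at most $\rho k\dim V$, since
enlarging $W$ by $V$ at least doubles the size of the fibre through each of
their points. Two consequences follow. Every fibre except a largest one,
$A_{z_0}$, has size at most $\rho k$. Also, any set of fibres of size at least
$L$ satisfies the hypothesis of Lemma~\ref{lem:sidon} with $M=\rho k/L$.

Call a fibre \emph{big} if it has at least $L_0=k/d^{1.1}$ points. We claim
that, for $1\le L\le L_0$, fewer than $\gamma k/L$ fibres have size at least
$L$. If not, let $Z$ be a set of $N=\lceil\gamma k/L\rceil$ such fibres, and
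note that $\gamma N/d\ge d^{0.02}$. We have $|Z+Z|\le2dk/L\le2dN/\gamma$, so at
least $N^2/2$ ordered pairs have a sum with at least $\gamma N/(4d)$ ordered
representations. Lemma~\ref{lem:sidon}, with $M=\rho N/\gamma$ and
$q=\lceil\gamma N/(8d)\rceil$, gives $N^2/2\le640\gamma^{-4}d^{-1/2}N^2$. This
is false for large $d$, proving the claim. Summing over powers of two, we see
that the union $A'$ of the big fibres has size $k'=k-O(\Delta)\ge k/2$.

\smallskip
\emph{Step 2: counting sums.} Let $Z$ now be the set of big fibres, and let
$R=|Z|\le d^{1.1}$. Call an unordered pair $\{z,y\}$ from $Z$, with $z=y$
allowed, \emph{clean} if it contains $z_0$ or if no other pair has the same
sum. Distinct clean pairs have distinct sums. By Lemma~\ref{lem:sidon} with
$q=1$ and $M=d^{0.14}$, there are $O(d^{1.86})$ unclean pairs, so
\begin{equation}\label{eq:unclean}
\sum_{\{z,y\}\text{ unclean}}\big(|A_z|+|A_y|\big)
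=O(d^{1.86}\rho k)=O(kd^{0.9})=O(d\Delta).
\end{equation}

Let $F$ be the affine hull of $A'+W$, so that $\dim F\le w+R-1$. An \emph{outer
cell} is a non-empty intersection of $A$ with a translate of $F$ other than
$F$. A \emph{cell} is a big fibre or an outer cell. Let $Q\le k$ be the number
of cells. Write $\delta(B,B')=|B+B'|-|B|-|B'|+1\ge0$, and put
\[
E=\sum_{\{z,y\}\text{ clean}}\delta(A_z,A_y)+\sum_{S\text{ outer}}\big(|A'+S|-k'\big).
\]
The sumsets appearing here are pairwise disjoint. The sum of $|A_z|+|A_y|-1$
over all pairs is $(R+1)k'-\binom{R+1}2\ge Rk'-R^2/2$, so \eqref{eq:unclean}
gives
\[
|A+A|\ge Qk'-R^2/2+E-O(d\Delta).
\]
As $R\le k'$, this first shows that $Q=O(d)$, and then that
$|A+A|\ge Qk-Q^2/2+E-O(d\Delta)$. Comparing with $|A+A|\le dk-d^2/2+k+t$, we
obtain
\begin{equation}\label{eq:key}
(Q-d)\Big(k-\frac{Q+d}2\Big)+E\le t+O(d\Delta).
\end{equation}

\smallskip
\emph{Step 3: few cells are singletons.} Let $Y$ be the image of $A$ under a
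linear map, and suppose that $y_1$ points of $Y$ have just one preimage. Since
$A$ has no apex, each of them occurs with non-zero coefficient in an affine
dependency among at most four points of $Y$. Greedily choosing such
dependencies, each involving a point not yet used, we find that
\[
\rank Y\le|Y|-1-y_1/4 .
\]
Taking $Y=A$ gives $d\le3k/4$, so the second factor in \eqref{eq:key} lies
between $k/8$ and $k$.

Let $Q_1$ be the number of singleton cells. If $L_0\le1$, then all fibres are
big, and we take $Y=A/W$. If $L_0>1$, then all singleton cells are outer, and
we take $Y$ to be the projection of $A$ along $F$. In both cases we get
$Q-d\ge Q_1/4-w$. It now follows from \eqref{eq:key} that
\[
E\le t+O(d\Delta),\qquad Q\le d+O\Big(\frac{t+d\Delta}k\Big)
\qquad\text{and}\qquad Q_1=O\Big(\frac{t+d\Delta}k\Big)=O(d/C).
\]
Hence at least $d-w-Q_1\ge d/2$ cells have two or more points.

\smallskip
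\emph{Step 4: the common difference.} Let $S$ be such a cell, and let $u$ be
the difference of its two largest points in the lexicographic order. Write
$c_u(B)$ for the number of maximal progressions with difference $u$ in $B$.
Adding $B$ to these two points gives $|B|+c_u(B)$ sums. Adding $\min B$ to the
other points of $S$ gives $|S|-2$ smaller ones. Thus
$c_u(B)\le1+\delta(B,S)$. It follows that $c_u(A')\le|A'+S|-k'$ if $S$ is
outer, and that
\[
c_u(A')\le R+\sum_{y:\,\{z,y\}\text{ clean}}\delta(A_z,A_y)
+\sum_{y:\,\{z,y\}\text{ unclean}}|A_y|
\]
if $S=A_z$. Averaging over $S$ and using \eqref{eq:unclean}, we find $u$ with
$c_u(A')\le Q+O(E/d+\Delta)$. Since $|A\setminus A'|=O(\Delta)$ and $d\le k$,
we conclude that $c_u(A)\le d+O(t/d+\Delta)$.
\end{proof}

\section{Sets with large excess}\label{sec:large}

In this section we prove Proposition~\ref{prop:large}. Define $\theta$ and
$\eta$ by
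\[
1/\theta=\max\big\{k^2/m,\,\log(n/k^2)\big\}\qquad\text{and}\qquad\eta=\theta^4 .
\]
Our assumptions give $\theta\to0$ and $\theta\ge\ell^{-252}$. For
$0\le c\le k$, put
\[
g(c)=m-\frac{k^2-c^2}2,\qquad \mu(c)=\frac{\max\{g(c),0\}}2+2\eta k^2,\qquad
\Psi(c)=\binom kc n^{k-c}\mu(c)^c .
\]
We will count enumerations $a\in[n]^k$ of members of $\Lambda$, so our target
is $2^{o(k)}k!\,\Phi$. The following comparison is proved in
Appendix~\ref{sec:calc}.

\begin{lem}\label{lem:trade}
\textup{(a)} If $g(c)\ge-\eta k^2$, then $\Psi(c)\le2^{o(k)}k!\,\Phi$.

\textup{(b)} If $g(c)\ge\theta^{1/2}k^2$, then
$n^{k-c}k^{2c}\theta^{-5k}\le k!\,\Phi$.
\end{lem}

For each $a$, fix a subspace $\cR\subset\cR(a)$ that minimises
$|A_\cR+A_\cR|+\eta k\dim\cR$, and write $c=\dim\cR$. Comparison with $\cR(a)$
gives $|A_\cR+A_\cR|\le m+\eta k^2$. Therefore
\begin{equation}\label{eq:t}
0\le t:=\ex(A_\cR)=|A_\cR+A_\cR|-\binom{k+1}2+\binom{c+1}2\le g(c)+\eta k^2 .
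\end{equation}
The point of this choice is the following count.

\begin{lem}\label{lem:complete}
Fix a subspace $\cK\subset\R^k$ of codimension $j$, and the inner products of
$a$ with the vectors of $\cK$. Then at most
\[
n^{j-r}\Big(\frac{k^2}\eta\Big)^r\frac{k^r}{r!}
\]
enumerations $a$ satisfy $\dim\cR-\dim(\cR\cap\cK)=r$.
\end{lem}

\begin{proof}
If $\cR'\subset\cR$ has codimension $i$, then by minimality $A_{\cR'}$ has at
least $i\eta k$ more sums than $A_\cR$. A sum of $A_\cR$ that splits into $b$
sums of $A_{\cR'}$ supplies $b-1$ quadruples in $\cR\setminus\cR'$, and
different sums supply different quadruples. Starting from $\cR'=\cR\cap\cK$
and adding one quadruple at a time, we obtain at least $r!(\eta k)^r$ sequences
of $r$ quadruples in $\cR$ that are independent modulo $\cK$. There are at most
$k^{4r}$ sequences of $r$ quadruples. Each independent one confines $a$ to an
affine space of dimension $j-r$, which has at most $n^{j-r}$ points in $[n]^k$.
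The lemma follows by double counting.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
By Lemma~\ref{lem:complete} with $\cK=0$, at most
$n^{k-c}k^{2c}\theta^{-5k}$ enumerations have a given value of $c$. By
Lemma~\ref{lem:trade}(b), we may therefore assume that
$g(c)\le\theta^{1/2}k^2$.

\smallskip
\emph{Step 1: a decomposition of $A_\cR$.} Put $b=\lfloor k^{0.9}/3\rfloor$. As
long as some $u\ne0$ has at least $k^{0.9}$ representations as a difference in
the current set, choose $b+1$ disjoint pairs $\{y,y+u\}$, and delete $y+u$ from
$b$ of them. Let $q$ be the total number of points deleted. Each of them is
expressed by a quadruple in $\cR$ in terms of points that survive its round.

Next, say that $x\in S$ has a \emph{collision} at $y\in S$ if $x+y$ is a sum of
two elements of $S\setminus\{x\}$. As long as some point of the current set has
fewer than $\eta k$ collisions, delete it. Let $j$ be the number of points
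deleted in this way, and let $B$ be the remaining set, of size $k'=k-q-j$.

Deleting a point from $S$ lowers $\binom{|S|+1}2-|S+S|$ by its number of
collisions. Together with \eqref{eq:t}, this gives
$\binom{c+1}2-t\le\binom{k'+1}2+qk+\eta k^2$, and hence
\begin{equation}\label{eq:ck}
c-k'\le O\big(\sqrt{qk}+\theta^{1/4}k\big).
\end{equation}

\smallskip
\emph{Step 2: counting the entries of $a$ on $B$.} For each $x\in B$, fix
$\lceil\eta k\rceil$ solutions of $x=v+v'-y$ in $B$, with $v,v'\ne x$ and with
distinct $y$. Since $x-v=v'-y\ne0$, Step~1 ensures that each point is used by
at most $2k^{0.9}+1$ of them. So each solution shares a point with at most
$7k^{0.9}$ solutions.

Let $T\subset B$ keep each point independently with probability $k^{-0.01}$.
The number of these solutions with $v,v',y\in T$ has mean at least
$\eta k^{0.97}$, and variance at most $7k^{0.9}$ times its mean. By Chebyshev's
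inequality, it is below $\eta k^{0.97}/2$ with probability $o(k^{-0.01})$. So
we can fix $T$ with $|T|\le3k^{0.99}$ such that all but $k^{0.99}$ points of
$B$ have at least $\eta k^{0.97}/2$ representations in $T+T-T$. In particular,
$\rank B\le4k^{0.99}$, so Lemma~\ref{lem:mono} and \eqref{eq:t} give
\begin{equation}\label{eq:core}
|B+B|\le g(c)+2\eta k^2\le2\theta^{1/2}k^2 .
\end{equation}

Now pass to the images of these points in $[n]$. Specifying $T$ and the
exceptional points costs $n^{O(k^{0.99})}=2^{o(k)}$. The other points lie in
the set $\Sigma$ of integers with at least $\eta k^{0.97}/2$ representations
in $T+T-T$, and $|\Sigma|\le54k^2/\eta$. Apply Lemma~\ref{lem:line} to them,
using \eqref{eq:core}. Once $O(\theta^{1/8}k)$ of them have been chosen from
$\Sigma$, the rest lie in a known set of size at most $\mu(c)$. The positions
of all these special entries can be chosen in $2^{o(k)}$ ways. As
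$|\Sigma|\le27\mu(c)/\eta^2$ and $\theta^{1/8}\log(1/\eta)\to0$, there are at
most $2^{o(k)}\mu(c)^{k'}$ choices for the entries of $a$ on $B$.

\smallskip
\emph{Step 3: counting the other entries.} Let $\cK$ be spanned by the vectors
$\be_i$ that correspond to $B$ and by the $q$ quadruples of Step~1. These
vectors are independent, so $\cK$ has codimension $j$. The entries on $B$
determine the inner products of $a$ with $\cK$. To specify $\cK$, we choose the
indices of $B$, an ordered list of the $q$ indices deleted first, and, for each
round, the surviving pair and the set of points $y$. Since
$k^2\binom kb\le k^{b/8}$, the number of choices is at most
\[
\frac{k!}{k'!\,j!}\,k^{q/8}\le\binom kj k^{9q/8}.
\]

Put $r=c-\dim(\cR\cap\cK)$ and $c'=k'+q+r=k-j+r$. The space $\cR\cap\cK$
contains the $q$ quadruples and all the affine dependencies of $B$. Hence
$c\le c'\le c+4k^{0.99}+1$, and \eqref{eq:ck} gives
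\begin{equation}\label{eq:r}
r=O\big(\sqrt{qk}+\theta^{1/4}k\big).
\end{equation}
Write $\mu=\mu(c')\ge\mu(c)$. By Lemma~\ref{lem:complete}, the number of
enumerations with given $c,q,j,r$ is at most
\[
2^{o(k)}\binom kjk^{9q/8}\mu^{k'}n^{j-r}\Big(\frac{k^2}\eta\Big)^r\frac{k^r}{r!}
\le2^{o(k)}\,\Psi(c')\,k^{-q/2}\Big(\frac{k^r}{\eta^rr!}\Big)^2 .
\]
Here we used $\mu\ge\eta k^2$ and $\binom kj\le\binom k{c'}\binom kr$.

If $q\ge k/\sqrt\ell$, then $k^{-q/2}$ outweighs the last factor, which is at
most $e^{O(k\log\ell)}$. Otherwise \eqref{eq:r} gives
$r=O((\ell^{-1/4}+\theta^{1/4})k)$, and the last factor is $2^{o(k)}$ because
$\log(1/\theta)=O(\log\ell)$. Finally, $g(c')\ge g(c)\ge-\eta k^2$ by
\eqref{eq:t}, so Lemma~\ref{lem:trade}(a) completes the proof.
\end{proof}

\section{Lower bound construction}\label{sec:lower}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
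Fix an admissible $d$ and write $\lambda=\lambda(d)$, noting that
$\lambda\le\lambda(1)\le\min\{n,k^2\}$. If $k-d+1$ elements of a $k$-set $A$
lie in a progression $P$ of length $\lambda$, then
\[
|A+A|\le2\lambda-1+(d-1)(k-d+1)+\binom d2\le m .
\]
If $A$ is a disjoint union of progressions of lengths $l_1,\dots,l_d$ with a
common difference, then
$|A+A|\le\sum_{i\le j}(l_i+l_j-1)=(d+1)k-\binom{d+1}2\le m$. It remains to
count these sets. Passing to a subsequence, we may assume that $n=O(k^2)$ or
$k^2=o(n)$.

Suppose that $n=O(k^2)$. Then $m=o(k^2)$ and $d=o(k)$, so $n^2$, $\binom kd$
and $\binom k{d-1}$ are all $2^{o(k)}$. Take $P=[\lambda]$, choose $k-d+1$ of
its elements, and add $d-1$ other elements of $[n]$. If $n\ge2k$, the last step
has at least $(2e)^{-d}\binom n{d-1}$ outcomes. If $n<2k$, then $d=O(1)$ and
$\binom n{d-1}=2^{o(k)}$. Each set arises at most $\binom k{d-1}$ times, which
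gives the bound.

Suppose now that $k^2=o(n)$. There are $\Omega(n^2/k^2)$ choices for $P$. For
each there are at least $\binom\lambda{k-d+1}\binom{n-k^2}{d-1}$ sets with
exactly $k-d+1$ elements in $P$. A set arises from at most $k^2\lambda^2$
progressions, since $P$ is determined by two of its elements and their
positions. This accounts for the first term of $\Phi$.

For the second term, choose a difference $u\le n/k^2$, and choose the lengths
in one of $\binom{k-1}{d-1}$ ways. Then choose the first terms one at a time in
$[n-n/k]$, so that no two progressions meet or can be joined. At most $3k^2$
values are forbidden at each step. A set arises at most $k^2d!$ times, so we
obtain at least $2^{-o(k)}\binom kdn^{d+1}/d!$ sets, as required.
\end{proof}

\section{The critical window}\label{sec:window}

In this section we prove Theorem~\ref{thm:window}. The formula is of mean-field
type, in the spirit of \cite{CD}. For uniform $f$, the quantity $S(f)$
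describes the sumset of a random set, as in \cite{HM}.

We first check that $H$ is continuous. Let $f$ be a density on $[0,L]$, and put
$f_\sigma(x)=f(x/\sigma)/\sigma$ for $0<\sigma<1$. Then
$h(f_\sigma)=h(f)+\log\sigma$, and $S(f_\sigma)=\int\sigma(1-e^{-u/\sigma})$,
where $u=(f*f)/2$. The derivative of the integrand with respect to $\sigma$ is
$1-e^{-v}-ve^{-v}\ge(1-e^{-v})^2/2$, where $v=u/\sigma\ge u$. By the
Cauchy--Schwarz inequality,
\[
S(f_\sigma)\le S(f)-(1-\sigma)S(f)^2/(4L).
\]
Thus a small loss of entropy absorbs any sufficiently small change in $\alpha$
and $\beta$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:window}]
Take $f$ with $S(f)<\alpha$, supported on a compact subinterval of $[0,\beta)$,
and with $h(f)$ close to $H(\alpha,\beta)$. Convolution with a narrow bump does
not decrease $h$ and hardly changes $S$, so we may take $f$ to be continuous.
Let $a_i=\lceil k^2x_i\rceil$, where $x_1,\dots,x_k$ are independent samples
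from $f$. Let $p$ be the law of $a_i$, so that $\max p=O(k^{-2})$.

Uniformly in $y$, the number of pairs $i<j$ with $a_i+a_j=y$ has $r$th
factorial moment $((f*f)(y/k^2)/2)^r+o(1)$, since overlapping pairs contribute
$O(1/k)$. Poisson approximation therefore gives $\E|A+A|=(S(f)+o(1))k^2$.
Changing one $a_i$ changes $|A+A|$ by at most $k$, so $|A+A|\le m$ with high
probability. Also, $\prod_ip(a_i)=k^{-2k}e^{-(h(f)+o(1))k}$ with high
probability, and the $a_i$ are distinct with probability bounded away from
zero. Hence $k!\,|\Lambda|\ge k^{2k}e^{(h(f)-o(1))k}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:window}]
Fix $C>0$ with $\log\beta-C<H(\alpha,\beta)$, so that any family of
$2^{o(k)}e^{-Ck}n^k/k!$ sets is negligible. Let $\gamma>0$ be small, and let
$\eps>0$ be small in terms of $C$ and $\gamma$. We write $h(p)$ for the Shannon
entropy of a probability vector $p$ on $[n]$, and $q_B$ for the uniform
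distribution on $B$. Two probability vectors are \emph{$\eps$-close} if all
their Fourier coefficients in $\Z_{2n}$ differ by at most $\eps$.

\smallskip
\emph{Step 1: a model for $A$.} Given a partition of $[n]$, obtain $p$ by
averaging $q_A$ over each part. Start with the trivial partition. Suppose that
$h(p)\ge\log n-C$ and that some character shows that $p$ is not $\eps$-close to
$q_A$. Then refine the partition according to which of $\lceil20/\eps\rceil$
equal arcs contains the value of that character. The new vector $p'$ satisfies
$\|p'-p\|_1\ge\eps/2$. Since $h(p)-h(p')$ is the relative entropy of $p'$ with
respect to $p$, Pinsker's inequality gives $h(p)-h(p')\ge\eps^2/8$.

The process thus stops after boundedly many steps, and there are $k^{O(1)}$
possible outcomes $p$. Every set that leads to $p$ satisfies
$\prod_{x\in A}p(x)=e^{-kh(p)}$, so there are at most $e^{kh(p)}/k!$ such sets.
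We may therefore assume that $h(p)\ge\log n-C$ and that $p$ is $\eps$-close to
$q_A$. The entropy bound implies that, for any $M>1$, the points with
$p(x)>M/n$ have total mass at most $(C+1)/\log M$. In particular,
$\max p=o(1)$.

\smallskip
\emph{Step 2: the size of the sumset.} Fix $p$, and put $F=k^2(p*p)/2$. We
claim that all but a negligible number of the sets leading to $p$ satisfy
\begin{equation}\label{eq:poisson}
|A+A|\ge\sum_y\big(1-e^{-F(y)}\big)-O(\gamma)k^2 .
\end{equation}
Enumerate $A$ at random, and let $A_i=\{a_1,\dots,a_i\}$. For $y\in[2n]$,
define
\[
w_i(y)=\mathbf 1[y\notin A_i+A_i]\,e^{-(1-(i+1)^2/k^2)F(y)},\qquad
Q_i=\sum_{y\in[2n]\setminus(A_i+A_i)}e^{-(1-i^2/k^2)F(y)} .
\]
Then $Q_k-Q_0=\sum_y(1-e^{-F(y)})-|A+A|$. Write
$w_i^q(x)=\sum_vq(v)w_i(x+v)$. We have
\[
Q_{i+1}\le\sum_yw_i(y)-\sum_{v\in A_i}w_i(a_{i+1}+v)
\qquad\text{and}\qquad
\sum_yw_i(y)-Q_i\le\Big(i+\frac12\Big)\langle p,w_i^p\rangle,
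\]
and so
\begin{equation}\label{eq:step}
Q_{i+1}-Q_i\le\tfrac12+i\big(\langle p,w_i^p\rangle-w_i^{q_{A_i}}(a_{i+1})\big).
\end{equation}

By Hoeffding's inequality for sampling without replacement, with high
probability both $q_{A_i}$ and $q_{A\setminus A_i}$ are $2\eps$-close to $p$
for all $\gamma k\le i\le(1-\gamma)k$. If $q_{A_i}$ is $2\eps$-close to $p$,
let $E_i$ be the set of $x\in[n]$ with $|w_i^{q_{A_i}}(x)-w_i^p(x)|>\gamma$,
and otherwise let $E_i=\emptyset$. This set depends only on $p$ and
$a_1,\dots,a_i$. By Parseval's identity, $|E_i|\le8\eps^2n/\gamma^2\le\eps n$.

Now put $M=e^{(C+1)/\gamma}$, and split $p=p_1+p_2$ with $0\le p_1\le M/n$ and
$\|p_2\|_1\le\gamma$. If $q_{A\setminus A_i}$ is $2\eps$-close to $p$, then
Parseval's identity also gives
\[
\big|\langle q_{A\setminus A_i}-p,w_i^p\rangle\big|
\le2\eps\|p_1\|_2\|w_i\|_2+2\gamma\le2\eps\sqrt{2M}+2\gamma\le3\gamma .
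\]
Given $a_1,\dots,a_i$, the law of $a_{i+1}$ is $q_{A\setminus A_i}$. Summing
\eqref{eq:step} and taking expectations, we get
$Q_k-Q_0\le O(\gamma)k^2+k\,\E N$, where $N$ is the number of $i$ with
$a_{i+1}\in E_i$. So \eqref{eq:poisson} holds unless $\E N\ge2\gamma k$, in
which case at least $\gamma k!$ enumerations of $A$ have $N\ge\gamma k$. But at
most $2^k\eps^{\gamma k}n^k\le\gamma e^{-Ck}n^k$ sequences in $[n]^k$ have
$N\ge\gamma k$. This proves the claim.

\smallskip
\emph{Step 3: rearrangement.} For finite $U,V\subset\Z$ and integers
$0\le s\le\min\{|U|,|V|\}$, Pollard's inequality~\cite{Pol} states that
$\sum_y\min\{1_U*1_V(y),s\}\ge s(|U|+|V|-s)$. It follows that, for every finite
$Y\subset\Z$,
\[
\sum_{y\in Y}1_U*1_V(y)\le\min_s\big\{s|Y|+(|U|-s)(|V|-s)\big\}
\le1+\int_{Y^\circ}1_{U^\circ}*1_{V^\circ},
\]
where $U^\circ$ is the real interval of length $|U|$ centred at $0$. Indeed,
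the integral equals the same minimum taken over real $s$.

Let $p^\circ=\int_0^\infty1_{\{p>\tau\}^\circ}\,d\tau$, and put
$F^\circ=k^2(p^\circ*p^\circ)/2$. Integrating over level sets gives
$\sum_YF\le\int_{Y^\circ}F^\circ+k^2(\max p)^2$. Apply this with
$Y=\{F>\tau\}$. As $F$ and $F^\circ$ have the same total mass, we obtain
$\sum\min\{F,\tau\}\ge\int\min\{F^\circ,\tau\}-o(k^2)$, uniformly in
$\tau\ge0$. Since $1-e^{-u}=\int_0^\infty\min\{u,\tau\}e^{-\tau}\,d\tau$, the
density $f(x)=k^2p^\circ(k^2x)$ satisfies
\[
\sum_y\big(1-e^{-F(y)}\big)\ge\big(S(f)-o(1)\big)k^2 .
\]
If some $A\in\Lambda$ satisfies \eqref{eq:poisson}, then
$S(f)\le\alpha+O(\gamma)$. Moreover, $f$ is supported on an interval of length
at most $\beta+o(1)$, and $h(p)=h(f)+2\log k$. By Step~1,
\[
k!\,|\Lambda|\le k^{2k}\exp\big(kH(\alpha+O(\gamma),\beta+\gamma)+o(k)\big).
\]
Letting $\gamma\to0$ and using the continuity of $H$ completes the proof.
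\end{proof}

\appendix
\section{Binomial calculations}\label{sec:calc}

\begin{lem}\label{lem:binom}
If $0\le s\le k^2$, $N\le(1+o(1))(k+s)$ and $0\le i=O(k/\ell^2)$, then
$\binom N{k-i}\le2^{o(k)}\binom{k+s}k$.
\end{lem}

\begin{proof}
We may assume that $N=(1+\eps)(k+s)$ with $0\le\eps=o(1)$, and then
$\binom N{k-i}\le k^i\binom Nk$. For $0\le x\le 2k$ we have
$\log\binom{(1+x)k}k=k\varphi(x)+O(\ell)$, where
$\varphi(x)=(1+x)\log(1+x)-x\log x$. This function is concave, with
$\varphi(0)=0$ and $0<\varphi'(x)\le1/x$. Treating $x\le1$ and $x>1$
separately gives
$\varphi(x+\eps(1+x))-\varphi(x)\le\max\{\varphi(2\eps),2\eps\}=o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trade}]
If $g(c)\ge\eta k^2$, then $c\ge2$, and $d=k-c+1$ satisfies
$t(d)\ge g(c)-2k\ge0$. As $k=o(n)$ and $k=o(\eta k^2)$, this term of $\Phi$
gives
\begin{equation}\label{eq:base}
k!\,\Phi\ge2^{-o(k)}\binom kcn^{k-c}\big(g(c)/2\big)^c .
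\end{equation}

(a) Let $b=\lceil4\theta^2k\rceil$ and $c'=\min\{k,c+b\}$. If $c'=c+b$, then
$g(c')\ge g(c)+8\eta k^2\ge2\mu(c)$. If $c'=k$, then
$g(c')=m\ge(2-o(1))\mu(c)$, because $\eta k^2\le\theta^3m$. Apply
\eqref{eq:base} to $c'$, and use $\binom kc\le\binom k{c'}\binom kb$ and
$n/\mu(c)\le e^{1/\theta}/\eta$. We obtain
\[
\Psi(c)\le2^{o(k)}\binom kb\big(e^{1/\theta}/\eta\big)^b\,k!\,\Phi
=2^{o(k)}k!\,\Phi .
\]

(b) Here $m\ge g(c)>\theta k^2$, so the definition of $\theta$ forces
$n=e^{1/\theta}k^2$. Let $b=\lfloor\theta^{1/2}k/2\rfloor$. Then $b\le c$,
since $c^2\ge2g(c)-k$, and $g(c-b)\ge g(c)-bk\ge\theta^{1/2}k^2/2$. Applying
\eqref{eq:base} to $c-b$ gives $k!\,\Phi\ge n^{k-c}k^{2c}e^{b/\theta}\theta^k$.
This suffices, as $b/\theta\ge6k\log(1/\theta)$ for small $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:abms}]
Put $\kappa=m\log(n/m)/k^2$. The factors $n^2$ and $\binom kd$ in $\Phi$ are
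$2^{o(k)}$. If $m=O(k)$, then $\kappa=o(1)$ and $d=O(1)$, and \eqref{eq:abms}
follows from $\lambda(d)\le(m+1)/2$. So we may assume that $m/k\to\infty$, in
which case $\binom{m/2}k=2^{o(k)}(m/2)^k/k!$.

For admissible $d$, write $j=d-1=o(k)$ and $x=jk/m\le2$. Then
$2\lambda(d)/m=1-x+o(1)$, and so
\[
\binom nj\binom{\lambda(d)}{k-j}\bigg/\binom{m/2}k
\le2^{o(k)}e^{\kappa xk}\big(1-x+o(1)\big)^{k-j},
\]
with equality up to a factor of $2^{o(k)}$ when $x$ is bounded away from $1$.
If $\kappa\le1+o(1)$, then the right-hand side is at most $2^{o(k)}$, since
$1-x\le e^{-x}$. If $\kappa\ge1+\eps$ along a subsequence, then choosing $x$
close to a small constant depending on $\eps$ makes it exponentially large. In
both cases Theorem~\ref{thm:main} gives the result.
\end{proof}

\end{document}
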